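\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{float}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rp}{\mathbb{R}^3_+}
\newcommand{\Pp}{\Pi_+}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Om}{\boldsymbol\Omega}
\newcommand{\ez}{\mathbf{e_z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Acal}{\mathcal{A}}

\title[Stable Growth of Vorticity in Head-On Collisions]
{Stable Growth of Vorticity in Head-On Collisions for the
Three-Dimensional Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

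\begin{document}
\raggedbottom

\begin{abstract}
The known lower bounds for the vorticity of colliding vortex rings
require exact axial symmetry and a pointwise sign condition. We remove
both assumptions. We consider smooth Euler flows in \(\R^3\) that are
symmetric under reflection in a plane, with compactly supported
vorticity vanishing on that plane. Take any axisymmetric swirl-free
datum of this kind whose net circulation \(\Gamma_0\) on one side of the
plane has the sign of a head-on collision, \(\Gamma_0>0\). We prove that
every solution starting near it either blows up in finite time or
satisfies
\[
 \|\boldsymbol\Omega(t)\|_{L^1(\mathbb R^3)}\geq\Gamma_0^{3/2}\,t^{1/2}
 \qquad\text{for all large }t.
\]
In the latter case every \(L^p\)-norm of the vorticity, including its
maximum, grows at least like \(t^{1/2}\). The perturbation need not have
any continuous symmetry. Only its kinetic energy and its trace on the
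plane have to be small, and its derivatives may be arbitrarily large.
Within the axisymmetric swirl-free class we also obtain power-law growth
for nonzero data with \(\Gamma_0=0\). Hence every nonzero solution in
that class has unbounded vorticity in at least one direction of time.
The proof rests on a Gaussian monotonicity formula for the circulation
and on a one-sided stability estimate in the energy norm.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

A central question about the three-dimensional Euler equations
\begin{equation}\label{eq:euler}
 \partial_tu+(u\cdot\nabla)u=-\nabla p,\qquad\nabla\cdot u=0,
\end{equation}
is whether unbounded growth of the vorticity \(\Om=\nabla\times u\) is a
robust phenomenon. The vorticity solves
\begin{equation}\label{eq:vorticity}
 \partial_t\Om=\nabla\times(u\times\Om),
\end{equation}
so vortex lines move with the fluid and \(\Om\) is amplified when they
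lengthen. A smooth solution can break down only if \(\Om\) becomes
unbounded \cite{BKM}. Yudovich \cite{Yudovich} regarded loss of
smoothness, in finite or infinite time, as inherent to ideal flow; see
also \cite{DrivasElgindi}. Finite-time singularities from smooth data
have recently been announced; see \cite{ABC} and the account in
\cite{Egamberganov}. It is a separate problem to find a mechanism of
growth that survives general perturbations.

The classical candidate is the head-on collision of two coaxial vortex
rings. It is usually modelled by an axisymmetric swirl-free flow,
\(\Om=\omega\,\mathbf{e_\theta}\), with \(\omega\) odd in \(z\) and
\(\omega\leq0\) for \(z>0\). Such flows are globally regular
\cite{UY,Danchin}. Childress \cite{Childress} predicted that
\(t^{4/3}\) is the largest possible growth rate of the vorticity
maximum, and Childress--Gilbert--Valiant \cite{CGV} proposed an eroding
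dipole that attains it. Lim--Jeong \cite{LimJeong} proved the upper
bound. Del Pino--Juneman--Musso--Wei \cite{DJMW} have now constructed a
pair of vortex patches that realizes the eroding dipole and grows at this
rate.

Lower bounds for all data in this class began with Choi--Jeong
\cite{CJ}. They were improved by Gustafson--Miller--Tsai \cite{GMT},
Egamberganov--Yao \cite{EY}, and Cao--Fan--Qin \cite{CFQ}. The last
paper, which is our starting point, shows that the vorticity maximum of a
patch grows linearly on most of each large dyadic interval. For general
data it gives, up to logarithms, the rate \(t^{1/4}\) at all large times
and the rate \(t^{1/2}\) on a set of times of density one.

These lower bounds depend on two features of the model. Axial symmetry
without swirl makes \(\omega/r\) a transported quantity. The sign
condition turns monotone moments into a priori bounds. Either feature can
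be destroyed by an arbitrarily small perturbation, and in the laboratory
colliding rings do lose their axial symmetry \cite{LimNickels}. Growth
that is stable within an axisymmetric class is known in other settings,
such as an annular cylinder \cite{KPY} or \(C^{1,\alpha}\) velocity
fields \cite{EGM}. We are not aware of a published result showing that
the growth in a collision persists without a continuous symmetry.

We prove such a result here. The pointwise sign condition is replaced by
the sign of one number, the net circulation. Axial symmetry is required
only of a reference flow, and the conclusion holds in a neighborhood of
that flow in a norm at the level of the kinetic energy.
Table~\ref{tab:bounds} compares the results.

\begin{table}[H]
\centering
\caption{Lower bounds for
\(\|\Om(t)\|_{L^p(\R^3)}\), \(1\leq p\leq\infty\), for smooth
mirror-symmetric flows}
\label{tab:bounds}
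\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{@{}llll@{}}
\toprule
Reference & Data & Rate & Times\\
\midrule
Egamberganov--Yao \cite{EY} & axisymmetric, one sign
 & \(t^{1/4}\) & a sequence\\
Cao--Fan--Qin \cite{CFQ} & axisymmetric, one sign
 & \(t^{1/4}(\log t)^{-25/12}\) & all large\\
Cao--Fan--Qin \cite{CFQ} & axisymmetric, one sign
 & \(t^{1/2}(\log t)^{-3/2}\) & density one\\
Theorem~\ref{thm:axisymmetric} & axisymmetric, \(\Gamma_0>0\)
 & \(t^{1/2}\) & all large\\
Theorem~\ref{thm:main} & 3D perturbations of these
 & \(t^{1/2}\), or blow-up & all large\\
\bottomrule
\end{tabular}
\end{table}

We keep the reflection symmetry, and we do not decide whether the
perturbed solutions blow up. Our exponent is smaller than those known for
axisymmetric patches in \cite{CFQ,DJMW}, and we do not claim that those
faster rates are stable.

\subsection{Setting and main results}

Write \(x=(y,z)\in\R^2\times\R\), \(r=|y|\), and \(\varrho=|x|\). Let
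\[
 \Rp=\{z>0\},\qquad\Sigma=\{z=0\},\qquad\Pp=\{(r,z):r>0,\ z>0\}.
\]
A vector field is \emph{mirror-symmetric} if its horizontal part is even
in \(z\) and its vertical part is odd in \(z\). Let \(\Xcal\) be the
linear space of divergence-free, mirror-symmetric fields
\(v\in H^3(\R^3)\) such that
\begin{equation}\label{eq:class}
 \nabla\times v\ \text{ has compact support and vanishes on }\Sigma.
\end{equation}
For example, \(\Xcal\) contains the velocity generated by any smooth
vortex compactly supported in \(\Rp\) together with its mirror image. We
put
\begin{equation}\label{eq:norm}
 E(v):=\frac12\|v\|_{L^2(\R^3)}^2=\int_{\Rp}|v|^2\dd x,\qquad
 \|v\|_*:=\|v\|_{L^2(\R^3)}+\int_{\R^2}\frac{|v(y,0)|}{1+|y|}\dd y.
\end{equation}
Each \(u_0\in\Xcal\) generates a unique solution of \eqref{eq:euler} in
\(C([0,T^*);H^3)\), where \(T^*\in(0,\infty]\) is the maximal time of
existence. If \(T^*<\infty\), then
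\(\int_0^{T^*}\|\Om(t)\|_{L^\infty}\dd t=\infty\); see
\cite{BKM,MajdaBertozzi}.

Let \(\Acal\subset\Xcal\) consist of the axisymmetric swirl-free fields
with vorticity \(\omega_0\mathbf{e_\theta}\in C_c^\infty(\R^3)\). Thus
\(\omega_0\) is odd in \(z\), but it may change sign in \(\Pp\). The
corresponding solutions exist for all \(t\in\R\). Define
\begin{equation}\label{eq:Gamma}
 \Gamma_0:=\iint_{\Pp}[-\omega_0]\dd r\dd z,\qquad
 m_0:=\iint_{\Pp}|\omega_0|\dd r\dd z.
\end{equation}
The sign condition of \cite{CJ,GMT,EY,CFQ} is the special case
\(\Gamma_0=m_0\).

\begin{theorem}\label{thm:main}
Let \(\bar u_0\in\Acal\) have circulation \(\Gamma_0>0\). There exist
\(\varepsilon>0\) and \(t_0>0\) such that, for every \(u_0\in\Xcal\) with
\(\|u_0-\bar u_0\|_*\leq\varepsilon\), the solution with datum \(u_0\)
satisfies
\begin{equation}\label{eq:main}
 \|\Om(t)\|_{L^1(\R^3)}\geq\Gamma_0^{3/2}\,t^{1/2}
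 \qquad(t_0\leq t<T^*).
\end{equation}
Consequently, either \(T^*<\infty\), or
\begin{equation}\label{eq:main-Lp}
 \liminf_{t\to\infty}\ t^{-1/2}
 \inf_{1\leq p\leq\infty}\|\Om(t)\|_{L^p(\R^3)}>0.
\end{equation}
In both cases \(\sup_{0\leq t<T^*}\|\Om(t)\|_{L^\infty(\R^3)}=\infty\).
\end{theorem}

The constants \(\varepsilon\) and \(t_0\) do not depend on any derivative
of \(u_0\). If the perturbation vanishes on \(\Sigma\), its
\(\|\cdot\|_*\)-norm equals its \(L^2\)-norm. The two norms are also
equivalent on perturbations whose vorticity lies in a fixed compact set
disjoint from \(\Sigma\); see \eqref{eq:norm-equivalence}. For such
perturbations, small kinetic energy is the only smallness assumption.

Theorem~\ref{thm:main} comes from a growth criterion that does not
involve axial symmetry of the flow. For \(L>0\) and \(v\in\Xcal\), define
\begin{equation}\label{eq:W}
 W_L(x):=-\frac{1-e^{-|x|^2/L^2}}{2\pi|x|^2}\,\ez\times x,\qquad
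 \Ccal(v,L):=\int_{\Rp}(\nabla\times v)\cdot W_L\dd x.
\end{equation}
We call \(\Ccal(v,L)\) the \emph{outer circulation} at scale \(L\). A
vortex ring around the \(z\)-axis contributes almost its whole
circulation if it is close to \(\Sigma\) and much wider than \(L\). It
contributes almost nothing if it is much narrower than \(L\).

\begin{theorem}\label{thm:criterion}
There is an absolute constant \(K>0\) with the following property. If
\(u_0\in\Xcal\) and, for some \(L_0>0\),
\begin{equation}\label{eq:criterion}
 \gamma:=\Ccal(u_0,L_0)-K\left(\frac{E(u_0)}{L_0}\right)^{1/2}>0,
\end{equation}
then
\begin{equation}\label{eq:criterion-growth}
 \|\Om(t)\|_{L^1(\R^3)}\geq\pi\gamma^{3/2}\,t^{1/2}
 \qquad(0\leq t<T^*).
\end{equation}
\end{theorem}

Remark~\ref{rem:examples} gives explicit data that satisfy
\eqref{eq:criterion} and need not be close to any axisymmetric flow. A
pair of colliding rings need not satisfy \eqref{eq:criterion} initially,
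but we show that it does so after a finite time. In the axisymmetric
class this leads to a statement about every nonzero solution.

\begin{theorem}\label{thm:axisymmetric}
Let \(u_0\in\Acal\) be nonzero.
\begin{enumerate}
\item[(i)] If \(\Gamma_0>0\), then \eqref{eq:main} and
\eqref{eq:main-Lp} hold with \(T^*=\infty\), and for every \(\sigma>0\),
\begin{equation}\label{eq:bulk}
 \liminf_{t\to\infty}\iint_{\Pp\cap\{r>\sigma t^{1/2}\}}
 [-\omega(r,z,t)]_+\dd r\dd z\geq\Gamma_0-3\sigma m_0^{1/2}.
\end{equation}
\item[(ii)] If \(\Gamma_0=0\), then there is \(c>0\) such that
\(\sup_{0\leq s\leq t}\|\Om(s)\|_{L^\infty(\R^3)}\geq ct^\kappa\) for all
large \(t\), where \(\kappa>0\) is an absolute constant.
\end{enumerate}
In particular, zero is the only datum in \(\Acal\) whose vorticity stays
bounded for all \(t\in\R\).
\end{theorem}

The proof gives \(\kappa=1/260\), which we have not tried to optimize.
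For one-signed data, \eqref{eq:bulk} says that all but an arbitrarily
small fraction of the circulation lies at distance
\(\gtrsim t^{1/2}\) from the axis at every large time.

Zero is the correct threshold for \(\Gamma_0\) in \eqref{eq:main} and
\eqref{eq:main-Lp}. Indeed, suppose that \(\omega_0\geq0\) in \(\Pp\), so
that the rings move apart. The monotonicity formula of \cite{CJ}, read
backward in time, shows that \(\iint_{\Pp}r^2|\omega|\dd r\dd z\) is
non-increasing. Since \(\omega/r\) is transported, the \(L^2\)- and
\(L^1\)-norms of the vorticity stay bounded for \(t\geq0\). Such data
exist for every negative value of \(\Gamma_0\).

\subsection{Outer circulation and proof strategy}

The following picture motivates the argument, although the proofs do not
use it. By \eqref{eq:class}, the velocity on \(\Sigma\) is a gradient
\(\nabla f\), and Bernoulli's law there reads
\[
 \partial_tf+\tfrac12|\nabla f|^2+p=0.
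\]
Up to an error \(O((E/L)^{1/2})\), the outer circulation is a Gaussian
average of \(-f\) at scale \(L\). The corresponding average of the
pressure is only \(O(E/L^3)\). On large scales \(f\) therefore behaves
like a subsolution of a Hamilton--Jacobi equation, and by the Hopf--Lax
formula a well of depth \(\gamma\) spreads to radius at least of order
\((\gamma t)^{1/2}\). The vortex lines that surround the well must
lengthen with it. The proof has four steps.

\begin{itemize}
\item\textbf{A monotonicity formula.}
For any time-dependent scale \(L(t)\), Proposition~\ref{prop:monotone}
gives
\[
 \frac{\dd}{\dd t}\Ccal(u(t),L(t))\geq-L'(t)^2-\frac{AE}{L(t)^3}.
\]
The terms on \(\Sigma\) combine into a square, and the terms in the
interior are bounded by the conserved energy. A suitable choice of
\(L(t)\) proves Theorem~\ref{thm:criterion}.

\item\textbf{One-sided stability.}
The outer circulation is not continuous in the energy norm. We transport
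\(W_L\) backward along the reference flow. The only term that the energy
cannot control is then a square with a favorable sign. Hence a small
perturbation can increase the outer circulation at a later time, but
cannot decrease it by much.

\item\textbf{From net circulation to outer circulation.}
In an axisymmetric swirl-free flow, circulation can escape upward across
height \(L\) only at the rate \(O(E/L^3)\). It also cannot remain within
distance \(L\) of the origin for times much longer than \(L^2\log L\).
Between these two time scales it has to leave along \(\Sigma\), and then
\eqref{eq:criterion} holds. This proves Theorem~\ref{thm:main} and
Theorem~\ref{thm:axisymmetric}(i).

\item\textbf{Zero net circulation.}
If the vorticity grows too slowly, the vertical moment of \(-\omega\)
decreases at a definite rate. This leaves a positive net circulation
below some large height, and the previous step applies again.
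\end{itemize}

Several ingredients come from earlier work. The axisymmetric multiplier
identity is that of Cao--Fan--Qin \cite[Lemma~3.1]{CFQ}, and
\eqref{eq:quadratic} below is its form without axial symmetry. The
monotonicity of the vertical moment is taken from Choi--Jeong \cite{CJ}.
The positive term on \(\Sigma\), and the idea of comparing it with the
circulation along the boundary of \(\Pp\), go back to Egamberganov--Yao
\cite{EY}. Estimates for the net vorticity of sign-changing planar flows
at the scale \(t^{1/2}\) appear in Iftimie--Lopes Filho--Nussenzveig
Lopes \cite{ILN}. The completion of a square under a Gaussian weight is
modelled on Huisken's formula \cite{Huisken}.

\medskip
\noindent\textbf{Organization of the paper:}
Section~\ref{sec:prelim} records the integral identities and one
interpolation estimate. Section~\ref{sec:proof} carries out the four
steps and ends with examples and remarks on the scope of the results.
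Appendix~\ref{app:parts} contains the integrations by parts.

\section{Preliminaries}\label{sec:prelim}

\subsection{Transport and integral identities}

Let \(u_0\in\Xcal\). The solution lies in
\(C([0,T^*);H^3)\cap C^1([0,T^*);H^2)\) and conserves \(E:=E(u_0)\). It
is mirror-symmetric by uniqueness, so its flow map \(X_t\) preserves
\(\Sigma\) and \(\Rp\). The Cauchy formula
\(\Om(X_t(a),t)=\nabla X_t(a)\Om_0(a)\) shows that \(u(t)\in\Xcal\) for
every \(t<T^*\). It also shows that the set \(\{\Om(t)\neq0\}\) has
constant volume \(\mathcal V_0\). Hence, if \(u_0\neq0\),
\begin{equation}\label{eq:volume}
 \|\Om(t)\|_{L^p(\R^3)}\geq\min\{1,\mathcal V_0^{-1}\}
 \|\Om(t)\|_{L^1(\R^3)},\qquad1\leq p\leq\infty.
\end{equation}

By the Biot--Savart law, every \(v\in\Xcal\) satisfies
\begin{equation}\label{eq:decay}
 |v(x)|\leq C(1+|x|)^{-2},\qquad|\nabla v(x)|\leq C(1+|x|)^{-3},
\end{equation}
with \(C\) depending on \(v\). In particular, \(\|v\|_*\) is finite.
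Suppose that \(\nabla\times v\) is supported in a compact set \(F\)
disjoint from \(\Sigma\). In the Biot--Savart integral, insert a cutoff
equal to one near \(F\) and supported away from \(\Sigma\), and integrate
by parts. This gives \(|v(y,0)|\leq C_F(1+|y|)^{-2}\|v\|_{L^2}\), and
therefore
\begin{equation}\label{eq:norm-equivalence}
 \|v\|_*\leq C_F\|v\|_{L^2(\R^3)}.
\end{equation}

Let \(n=-\ez\) be the outer normal of \(\Rp\). We call a smooth vector
field \(W\) \emph{admissible} if \(W\) and \(V:=\nabla\times W\) satisfy
\[
 |W(x)|\leq C(1+|x|)^{-1},\qquad|V(x)|\leq C(1+|x|)^{-2},\qquad
 |\nabla V(x)|\leq C.
\]

\begin{lemma}\label{lem:identities}
For \(v\in\Xcal\) and admissible \(W\),
\begin{align}
 \int_{\Rp}(\nabla\times v)\cdot W\dd x
 &=\int_{\Rp}v\cdot V\dd x+\int_\Sigma(n\times v)\cdot W\dd y,
 \label{eq:linear}\\
 \int_{\Rp}[v\times(\nabla\times v)]\cdot V\dd x
 &=\frac12\int_\Sigma(V\cdot n)|v|^2\dd y
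 +\int_{\Rp}\nabla V:(v\otimes v)\dd x.
 \label{eq:quadratic}
\end{align}
If \(u\) is a solution with datum in \(\Xcal\), and \(W=W(x,t)\) is
smooth in \(x\) and \(C^1\) in \(t\), then
\begin{equation}\label{eq:evolution}
 \frac{\dd}{\dd t}\int_{\Rp}\Om\cdot W\dd x
 =\int_{\Rp}\Om\cdot\partial_tW\dd x
 +\int_{\Rp}(u\times\Om)\cdot V\dd x.
\end{equation}
\end{lemma}

The proof is given in Appendix~\ref{app:parts}.

\subsection{Axisymmetric flows and moments}

Let \(u_0\in\Acal\). The solution is smooth, global, axisymmetric, and
swirl-free \cite{UY,MajdaBertozzi}. On \(\Pp\), put
\[
 \eta:=-\omega=\partial_ru^z-\partial_zu^r.
\]
The ratio \(\eta/r\) is transported, and the flow preserves
\(r\dd r\dd z\). Thus \(\iint_{\Pp}\eta\dd r\dd z=\Gamma_0\) and
\(\iint_{\Pp}|\eta|\dd r\dd z=m_0\) at all times. We use the estimate
\(\|u^r/r\|_{L^\infty}\leq C\|\omega/r\|_{L^{3,1}(\R^3)}\) from
\cite{Danchin}. Its right-hand side is conserved, so
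\begin{equation}\label{eq:axis-bound}
 |u^r(r,z,t)|\leq C_0r\qquad\text{for all }t,
\end{equation}
where \(C_0\) depends only on \(u_0\).

\begin{lemma}\label{lem:multiplier}
If \(\phi\in C^2([0,\infty)^2)\) has bounded first and second
derivatives, then
\begin{equation}\label{eq:multiplier}
\begin{aligned}
 \frac{\dd}{\dd t}\iint_{\Pp}\phi\eta\dd r\dd z
 ={}&\frac12\int_0^\infty\phi_r(r,0)u^r(r,0,t)^2\dd r
 -\frac12\int_0^\infty\phi_z(0,z)u^z(0,z,t)^2\dd z\\
 &+\iint_{\Pp}Q_\phi\dd r\dd z,
\end{aligned}
\end{equation}
where
\[
 Q_\phi:=\left(\phi_{rz}-\frac{\phi_z}{r}\right)(u^r)^2
 -\phi_{rz}(u^z)^2
 +\left(\phi_{zz}-\phi_{rr}+\frac{\phi_r}{r}\right)u^ru^z.
\]
If \(\phi\in C^1([0,\infty)^2)\) satisfies
\(|\phi|\leq C\log(2+\varrho)\) and \(|\nabla\phi|\leq C/(1+\varrho)\),
then
\begin{equation}\label{eq:stokes}
\begin{aligned}
 \iint_{\Pp}\phi\eta\dd r\dd z
 ={}&\int_0^\infty(\phi u^r)(r,0,t)\dd r
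 -\int_0^\infty(\phi u^z)(0,z,t)\dd z\\
 &+\iint_{\Pp}(\phi_zu^r-\phi_ru^z)\dd r\dd z.
\end{aligned}
\end{equation}
\end{lemma}

Identity \eqref{eq:multiplier} is stated in \cite{CFQ} for one-signed
vorticity and compactly supported \(\phi\). Appendix~\ref{app:parts}
verifies it in the present setting. Set
\[
 Z(t):=\iint_{\Pp}z\eta\dd r\dd z,\qquad
 D(t):=\iint_{\Pp}\frac{(u^r)^2}{r}\dd r\dd z.
\]
The choice \(\phi=z\) in \eqref{eq:multiplier} gives
\begin{equation}\label{eq:Z}
 Z'(t)\leq-D(t).
\end{equation}

\subsection{An interpolation estimate}

The dissipation \(D\) involves only the radial velocity. The next lemma
shows that it cannot be small unless the vorticity is large. We need this
only when \(\Gamma_0=0\).

\begin{lemma}\label{lem:interpolation}
There is an absolute constant \(C\) such that, for \(u_0\in\Acal\) and
every \(t\),
\begin{equation}\label{eq:interpolation}
 E^{15}\leq C\,D(t)\,\|\Om(t)\|_{L^{7/6}(\R^3)}^{28}.
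\end{equation}
\end{lemma}

\begin{proof}
Fix \(t\). Double integrals are over \(\Pp\) with respect to
\(\dd r\dd z\). Let \(\psi(r,z)=-\int_0^rs\,u^z(s,z)\dd s\). Then
\(\psi_r=-ru^z\), \(\psi_z=ru^r\), and \(\psi=0\) on \(\partial\Pp\). By
\eqref{eq:decay}, we may take \(\phi=\psi\) in \eqref{eq:stokes}. Hence
\[
 e:=\frac{E}{2\pi}=\iint\frac{|\nabla\psi|^2}{r}=\iint\psi\eta,
 \qquad D=\iint\frac{\psi_z^2}{r^3}.
\]
Hardy's inequality in \(r\) gives \(\iint\psi^2r^{-3}\leq e\). We also
have
\[
 \sup_r\frac{\psi^2}{r^2}\leq\frac12\int_0^\infty\frac{\psi_r^2}{r}\dd r,
 \qquad
 \sup_z\psi^2\leq2\int_0^\infty|\psi\psi_z|\dd z.
\]
It follows that
\begin{equation}\label{eq:L4}
 \iint\frac{\psi^4}{r^5}
 \leq\left(\int_0^\infty\sup_r\frac{\psi^2}{r^2}\dd z\right)
 \left(\int_0^\infty\sup_z\frac{\psi^2}{r^3}\dd r\right)
 \leq e^{3/2}D^{1/2}.
\end{equation}

Next, tile \(\Pp\) by the squares
\(q=[2^j,2^{j+1}]\times[i2^j,(i+1)2^j]\), with integers \(j\) and
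\(i\geq0\). The rescaled planar embedding \(H^1\subset L^{10}\) gives
\[
 \iint_q\frac{\psi^{10}}{r^7}
 \leq C\left(\iint_q\frac{|\nabla\psi|^2}{r}+\frac{\psi^2}{r^3}\right)^5.
\]
Summing over the squares yields \(\iint\psi^{10}r^{-7}\leq Ce^5\). By
Cauchy--Schwarz and \eqref{eq:L4}, we get
\(\iint|\psi|^7r^{-6}\leq Ce^{13/4}D^{1/4}\). H\"older's inequality now
gives
\[
 e\leq\left(\iint\frac{|\psi|^7}{r^6}\right)^{1/7}
 \left(\iint r|\eta|^{7/6}\right)^{6/7}
 \leq Ce^{13/28}D^{1/28}\|\Om\|_{L^{7/6}(\R^3)},
\]
which is \eqref{eq:interpolation}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

The first two subsections apply to arbitrary solutions in \(\Xcal\).
Axial symmetry enters only in Section~\ref{sec:entry}.

\subsection{A monotonicity formula for the outer circulation}

The field \(W_1\) is smooth on \(\R^3\). At infinity it differs from a
field homogeneous of degree \(-1\) by a term of Gaussian decay. Since
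\(W_L(x)=L^{-1}W_1(x/L)\), every \(W_L\) is admissible. With
\(V_L:=\nabla\times W_L\), we have
\begin{equation}\label{eq:W-bounds}
 \|W_L\|_{L^\infty}\leq\frac1{2\pi L},\qquad
 \|V_L\|_{L^2(\Rp)}=a_0L^{-1/2},\qquad
 \|\nabla V_L\|_{L^\infty}=a_1L^{-3},
\end{equation}
where \(a_0,a_1\) are absolute constants. The first bound uses
\(1-e^{-s^2}\leq s\) for \(s\geq0\).

On \(\Sigma\), the angular component of \(W_L\) satisfies
\(rW_L^\theta=-(1-e^{-r^2/L^2})/(2\pi)\). Therefore
\begin{equation}\label{eq:Gaussian}
 V_L\cdot n=-\frac1r\partial_r(rW_L^\theta)
 =G_L(y):=\frac{e^{-|y|^2/L^2}}{\pi L^2},\qquad
 \int_{\R^2}G_L|y|^2\dd y=L^2.
\end{equation}
The derivative with respect to the scale is
\[
 Y_L:=\partial_LW_L=\frac{e^{-|x|^2/L^2}}{\pi L^3}\,\ez\times x.
\]
This field is admissible, and
\(\|\nabla\times Y_L\|_{L^2(\Rp)}=a_2L^{-3/2}\) for an absolute constant
\(a_2\). Fix
\begin{equation}\label{eq:constants}
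 A:=a_1+\tfrac12a_2^2,\qquad K:=6A^{1/2}.
\end{equation}

\begin{proposition}\label{prop:monotone}
Let \(u_0\in\Xcal\), and let \(L(t)\) be a positive \(C^1\) function.
Then, for \(0\leq t<T^*\),
\begin{equation}\label{eq:monotone}
 \frac{\dd}{\dd t}\Ccal(u(t),L(t))
 \geq\frac12\int_\Sigma G_L\left|u-\frac{L'}{L}y\right|^2\dd y
 -(L')^2-\frac{AE}{L^3}.
\end{equation}
\end{proposition}

\begin{proof}
For fixed \(L\), identities \eqref{eq:evolution}, \eqref{eq:quadratic},
and \eqref{eq:Gaussian} give
\begin{equation}\label{eq:dt-C}
 \partial_t\Ccal(u(t),L)=\frac12\int_\Sigma G_L|u|^2\dd y
 +\int_{\Rp}\nabla V_L:(u\otimes u)\dd x.
\end{equation}
On \(\Sigma\) we have \((n\times u)\cdot(\ez\times x)=-u\cdot y\). Hence
\eqref{eq:linear}, applied to \(Y_L\), gives
\begin{equation}\label{eq:dL-C}
 \partial_L\Ccal(u(t),L)=-\frac1L\int_\Sigma G_L\,u\cdot y\dd y
 +\int_{\Rp}u\cdot(\nabla\times Y_L)\dd x.
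\end{equation}
Add \(L'\) times \eqref{eq:dL-C} to \eqref{eq:dt-C}. By
\eqref{eq:Gaussian}, the two integrals over \(\Sigma\) sum to
\[
 \frac12\int_\Sigma G_L\left|u-\frac{L'}{L}y\right|^2\dd y
 -\frac12(L')^2.
\]
The two integrals over \(\Rp\) contribute at most
\[
 \frac{a_1E}{L^3}+\frac{a_2|L'|E^{1/2}}{L^{3/2}}
 \leq\frac12(L')^2+\frac{AE}{L^3}
\]
in absolute value. This proves \eqref{eq:monotone}.
\end{proof}

We now choose the scale. For \(v\in\Xcal\) and \(L>0\), write
\begin{equation}\label{eq:margin}
 \Delta(v,L):=\Ccal(v,L)-K\left(\frac{E(v)}{L}\right)^{1/2}.
\end{equation}

\begin{proposition}\label{prop:spreading}
Let \(u_0\in\Xcal\), \(L_0>0\), \(0<t<T^*\), and \(\lambda>0\). Then
there exists \(L\geq\lambda\) such that
\begin{equation}\label{eq:spreading}
 \Ccal(u(t),L)\geq\Delta(u_0,L_0)-\frac{2\lambda^2}{t}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume \(E>0\). Let
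\[
 \ell(s):=\left(L_0^{5/2}+\tfrac52(AE)^{1/2}s\right)^{2/5}.
\]
Then \(\ell(0)=L_0\) and \((\ell')^2=AE\ell^{-3}\), so
\[
 \int_0^\infty(\ell')^2\dd s=\int_0^\infty\frac{AE}{\ell^3}\dd s
 =(AE)^{1/2}\int_{L_0}^\infty\ell^{-3/2}\dd\ell
 =2\left(\frac{AE}{L_0}\right)^{1/2}.
\]
Take \(L(s)=\ell(s)+\lambda s/t\) for \(0\leq s\leq t\). Since
\(L\geq\ell\) and \((L')^2\leq2(\ell')^2+2\lambda^2/t^2\),
\[
 \int_0^t\left[(L')^2+\frac{AE}{L^3}\right]\dd s
 \leq6\left(\frac{AE}{L_0}\right)^{1/2}+\frac{2\lambda^2}{t}.
\]
Integrating \eqref{eq:monotone} gives \eqref{eq:spreading} with
\(L=L(t)\geq\lambda\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
For \(0<t<T^*\), apply Proposition~\ref{prop:spreading} with
\(\lambda=\frac12(\gamma t)^{1/2}\). We obtain \(L\geq\lambda\) with
\(\Ccal(u(t),L)\geq\gamma/2\). On the other hand, \eqref{eq:W-bounds} and
the reflection symmetry give
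\[
 \Ccal(u(t),L)\leq\frac{\|\Om(t)\|_{L^1(\Rp)}}{2\pi L}
 \leq\frac{\|\Om(t)\|_{L^1(\R^3)}}{4\pi\lambda}.
\]
Thus
\(\|\Om(t)\|_{L^1(\R^3)}\geq2\pi\gamma\lambda=\pi\gamma^{3/2}t^{1/2}\).
\end{proof}

\subsection{One-sided stability in the energy norm}

By \eqref{eq:linear}, the outer circulation depends on the trace of the
velocity on \(\Sigma\). A perturbation that is small in \(\|\cdot\|_*\)
stays small in \(L^2\) on bounded time intervals, but we have no control
of its trace at positive times. The next proposition shows that a lower
bound survives nevertheless.

\begin{proposition}\label{prop:stability}
Let \(\bar u_0\in\Xcal\) belong to every \(H^k(\R^3)\), and suppose that
its solution \(\bar u\) exists on \([0,\tau]\). For each \(L>0\) there is
\(C=C(\bar u,\tau,L)\) with the following property. If \(u_0\in\Xcal\),
\(\|u_0-\bar u_0\|_*\leq1\), and the solution \(u\) exists on
\([0,\tau]\), then
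\begin{equation}\label{eq:stability}
 \Ccal(u(\tau),L)\geq\Ccal(\bar u(\tau),L)-C\|u_0-\bar u_0\|_*.
\end{equation}
\end{proposition}

\begin{proof}
Constants in this proof depend only on \(\bar u\), \(\tau\), and \(L\).
Put \(w=u-\bar u\) and \(\bar\Om=\nabla\times\bar u\). The standard
identity
\[
 \frac12\frac{\dd}{\dd t}\|w\|_{L^2}^2
 =-\int_{\R^3}w\cdot(w\cdot\nabla)\bar u\dd x
\]
gives
\begin{equation}\label{eq:relative-energy}
 \|w(t)\|_{L^2}\leq C\|w(0)\|_{L^2}\qquad(0\leq t\leq\tau).
\end{equation}

\smallskip
\noindent\emph{Step 1: The transported test field.}
Let \(\Phi_t(x)\) be the position at time \(\tau\) of the particle of the
flow \(\bar u\) that is at \(x\) at time \(t\). Thus
\(\partial_t\Phi_t+(\bar u\cdot\nabla)\Phi_t=0\) and
\(\Phi_\tau=\mathrm{id}\). Define
\[
 W(\cdot,t):=\sum_{j=1}^3(W_L^j\circ\Phi_t)\nabla\Phi_t^j,\qquad
 V:=\nabla\times W=(\nabla\Phi_t)^{-1}(V_L\circ\Phi_t).
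\]
This is the pullback of \(W_L\), viewed as a one-form, and the formula
for \(V\) uses \(\det\nabla\Phi_t=1\). We have \(W(\cdot,\tau)=W_L\) and
\(\partial_tW_i=-\bar u\cdot\nabla W_i-\sum_jW_j\partial_i\bar u^j\),
that is,
\begin{equation}\label{eq:adjoint}
 \partial_tW=\bar u\times V-\nabla(\bar u\cdot W).
\end{equation}
The map \(\Phi_t-\mathrm{id}\) and all its derivatives are bounded. Hence
\(W(\cdot,t)\) is admissible, uniformly for \(0\leq t\leq\tau\).

The restriction of \(\Phi_t\) to \(\Sigma\) is a diffeomorphism of
\(\Sigma\) isotopic to the identity, so its planar Jacobian \(J_t\) is
positive. The planar curl of a pullback is the pullback of the planar
curl. Therefore, by \eqref{eq:Gaussian},
\begin{equation}\label{eq:sign}
 V\cdot n=J_t\,(G_L\circ\Phi_t)\geq0\qquad\text{on }\Sigma.
\end{equation}

\smallskip
\noindent\emph{Step 2: The relative identity.}
The field \(\Om\) is divergence-free, compactly supported, and zero on
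\(\Sigma\), so it is orthogonal to gradients in \(\Rp\). Also,
\(\Om\cdot(\bar u\times V)=-(\bar u\times\Om)\cdot V\). Thus
\eqref{eq:evolution} and \eqref{eq:adjoint} give
\begin{equation}\label{eq:relative}
 \frac{\dd}{\dd t}\int_{\Rp}\Om\cdot W\dd x
 =\int_{\Rp}(w\times\Om)\cdot V\dd x.
\end{equation}
Taking \(u=\bar u\) shows that \(\int_{\Rp}\bar\Om\cdot W\dd x\) is
constant in time.

Write \(\Om=\nabla\times w+\bar\Om\), and apply \eqref{eq:quadratic} to
\(w(t)\in\Xcal\). The right-hand side of \eqref{eq:relative} becomes
\[
 \frac12\int_\Sigma(V\cdot n)|w|^2\dd y
 +\int_{\Rp}\nabla V:(w\otimes w)\dd x
 +\int_{\Rp}(w\times\bar\Om)\cdot V\dd x.
\]
The first term is nonnegative by \eqref{eq:sign}. The other two are
bounded in absolute value by \(C(\|w\|_{L^2}^2+\|w\|_{L^2})\).
Integrating in time and using \eqref{eq:relative-energy}, we find
\[
 \Ccal(u(\tau),L)-\Ccal(\bar u(\tau),L)
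 \geq\int_{\Rp}[\nabla\times w(x,0)]\cdot W(x,0)\dd x-C\|w(0)\|_{L^2}.
\]
By \eqref{eq:linear} and the admissibility of \(W(\cdot,0)\), the
remaining integral is at most \(C\|w(0)\|_*\) in absolute value. This
proves \eqref{eq:stability}.
\end{proof}

\subsection{From net circulation to outer circulation}\label{sec:entry}

Throughout this subsection, \(u_0\in\Acal\). We abbreviate
\(\Ccal(t,L)=\Ccal(u(t),L)\). Angular integration in \eqref{eq:W} gives
\begin{equation}\label{eq:C-axisymmetric}
 \Ccal(t,L)=\iint_{\Pp}h_L\eta\dd r\dd z,\qquad
 h_L:=\frac{r^2}{\varrho^2}\bigl(1-e^{-\varrho^2/L^2}\bigr),
\end{equation}
and \(0\leq h_L\leq\min\{1,r^2/L^2\}\). We complement \(h_L\) by a weight
concentrated near the origin:
\[
 k_L:=e^{-z/L-r^2/L^2},\qquad
 I(t,L):=\iint_{\Pp}k_L\eta\dd r\dd z,\qquad
 B(t,L):=\Ccal(t,L)+I(t,L).
\]
The weight \(h_L+k_L\) of \(B\) equals one on \(z=0\). It decays along
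the axis above height \(L\). We have
\[
 h_L+k_L-1+\frac zL
 =\left(e^{-z/L}-1+\frac zL\right)
 -e^{-z/L}\bigl(1-e^{-r^2/L^2}\bigr)+h_L,
\]
and the right-hand side lies between \(-r^2/L^2\) and
\((r^2+z^2/2)/L^2\). If the vorticity at time \(t\) is supported in
\(\{\varrho\leq S(t)\}\), it follows that
\begin{equation}\label{eq:B-expansion}
 \left|B(t,L)-\Gamma_0+\frac{Z(t)}L\right|\leq\frac{m_0S(t)^2}{L^2}.
\end{equation}

\begin{proposition}\label{prop:entry}
There is a constant \(C\), depending only on \(u_0\), such that for every
\(t_1\geq0\) and \(L\geq2\) there exists
\(\tau\in[t_1,t_1+L^{5/2}]\) with
\begin{equation}\label{eq:entry}
 \Delta(u(\tau),L)\geq B(t_1,L)-CL^{-1/5}.
\end{equation}
\end{proposition}

\begin{proof}
Fix \(L\) and omit it from the notation. Constants depend only on \(E\),
\(m_0\), and the constant \(C_0\) in \eqref{eq:axis-bound}. Define the
nonnegative quantities
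\begin{align*}
 \mathcal P(t)&:=\frac12\int_\Sigma G_L|u|^2\dd y
 =\frac1{L^2}\int_0^\infty re^{-r^2/L^2}u^r(r,0,t)^2\dd r,\\
 \mathcal Q(t)&:=\frac1{2L}\iint_{\Pp}\frac{k\,(u^r)^2}{r}\dd r\dd z
 +\frac1{2L}\int_0^\infty e^{-z/L}u^z(0,z,t)^2\dd z.
\end{align*}

\smallskip
\noindent\emph{Step 1: Two differential inequalities.}
Direct differentiation gives
\[
 Q_k=k\left[\left(\frac1{Lr}+\frac{2r}{L^3}\right)(u^r)^2
 -\frac{2r}{L^3}(u^z)^2
 +\frac1{L^2}\left(1-\frac{4r^2}{L^2}\right)u^ru^z\right].
\]
By Young's inequality, the mixed term is at most
\[
 \frac{k\,(u^r)^2}{2Lr}
 +\frac{r}{2L^3}\,k\left(1-\frac{4r^2}{L^2}\right)^2(u^z)^2
\]
in absolute value. The factor \(k(1-4r^2/L^2)^2\) is bounded by an
absolute constant, so
\[
 Q_k\geq\frac{k\,(u^r)^2}{2Lr}-\frac{C}{L^3}\,r(u^z)^2.
\]
For \(\phi=k\), the first boundary term in \eqref{eq:multiplier} equals
\(-\mathcal P\), and the second equals the axis part of \(\mathcal Q\).
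Together with \eqref{eq:dt-C}, this yields
\[
 I'\geq\mathcal Q-\mathcal P-CL^{-3},\qquad
 \Ccal'\geq\mathcal P-CL^{-3}.
\]
Consequently,
\begin{equation}\label{eq:two-inequalities}
 B'\geq-CL^{-3},\qquad
 (B+\Ccal)'\geq\mathcal P+\mathcal Q-CL^{-3}.
\end{equation}

Integrate over \([t_1,t_1+L^{5/2}]\). Since \(|B+\Ccal|\leq3m_0\), the
integral of \(\mathcal P+\mathcal Q\) over this interval is at most
\(C\). Hence the interval contains a time \(\tau\) such that
\begin{equation}\label{eq:good-time}
 \mathcal P(\tau)+\mathcal Q(\tau)\leq CL^{-5/2},\qquad
 B(\tau)\geq B(t_1)-CL^{-1/2}.
\end{equation}

\smallskip
\noindent\emph{Step 2: The inner circulation is small at time \(\tau\).}
We apply \eqref{eq:stokes} with \(\phi=k\) and estimate its four terms.
On \(z=0\), use \eqref{eq:axis-bound} for \(r<1/L\) and Cauchy--Schwarz
for \(r>1/L\):
\begin{align*}
 \int_0^\infty e^{-r^2/L^2}|u^r(r,0)|\dd r
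 &\leq\frac{C_0}{L^2}
 +\left(\int_{1/L}^\infty e^{-r^2/L^2}\frac{\dd r}r\right)^{1/2}
 L\mathcal P^{1/2}\\
 &\leq\frac{C_0}{L^2}+CL(\log L)^{1/2}\mathcal P^{1/2}.
\end{align*}
Since \(\iint_{\Pp}rk\dd r\dd z=L^3/2\), Cauchy--Schwarz also gives
\begin{align*}
 \int_0^\infty e^{-z/L}|u^z(0,z)|\dd z
 &\leq L^{1/2}(2L\mathcal Q)^{1/2},\\
 \iint_{\Pp}|k_zu^r|\dd r\dd z
 &\leq L^{-1}(L^3/2)^{1/2}(2L\mathcal Q)^{1/2},\\
 \iint_{\Pp}|k_ru^z|\dd r\dd z
 &\leq2L^{-2}(L^3/2)^{1/2}E^{1/2}.
\end{align*}
Adding these bounds and using \eqref{eq:good-time}, we obtain
\[
 |I(\tau)|\leq CL(\log L)^{1/2}
 [\mathcal P(\tau)+\mathcal Q(\tau)]^{1/2}+CL^{-1/2}
 \leq CL^{-1/4}(\log L)^{1/2}\leq CL^{-1/5}.
\]
Therefore \(\Ccal(\tau)=B(\tau)-I(\tau)\geq B(t_1)-CL^{-1/5}\).
Subtracting \(K(E/L)^{1/2}\) proves \eqref{eq:entry}.
\end{proof}

By \eqref{eq:B-expansion}, \(B(0,L)\to\Gamma_0\) as \(L\to\infty\).
Proposition~\ref{prop:entry} with \(t_1=0\) therefore shows that
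\begin{equation}\label{eq:sup-margin}
 \sup_{\tau\geq0,\ L>0}\Delta(u(\tau),L)\geq\Gamma_0
 \qquad\text{for every }u_0\in\Acal.
\end{equation}

\subsection{Growth of the vorticity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:sup-margin}, we can fix \(\tau\geq0\) and \(L>0\) such that
\(\Delta(\bar u(\tau),L)\geq\frac34\Gamma_0\). Put \(t_0=2\tau+1\). Let
\(u_0\in\Xcal\) satisfy \(\|u_0-\bar u_0\|_*\leq\varepsilon\leq1\). If
\(T^*\leq\tau\), then \eqref{eq:main} holds vacuously. Suppose that
\(T^*>\tau\).

We have \(|E(u_0)^{1/2}-E(\bar u_0)^{1/2}|\leq\varepsilon\). Energy
conservation and Proposition~\ref{prop:stability} give
\[
 \Delta(u(\tau),L)\geq\tfrac34\Gamma_0-(C+KL^{-1/2})\varepsilon,
\]
where \(C\) is independent of \(u_0\). Choose \(\varepsilon\) so that the
right-hand side is at least \(\frac23\Gamma_0\). We now apply
Theorem~\ref{thm:criterion} with datum \(u(\tau)\in\Xcal\). For
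\(t_0\leq t<T^*\) we have \(t-\tau\geq t/2\), and hence
\[
 \|\Om(t)\|_{L^1(\R^3)}
 \geq\pi\left(\tfrac23\Gamma_0\right)^{3/2}(t-\tau)^{1/2}
 \geq\frac{2\pi}{3\sqrt3}\,\Gamma_0^{3/2}t^{1/2}
 \geq\Gamma_0^{3/2}t^{1/2}.
\]
This is \eqref{eq:main}. If \(T^*=\infty\), then \eqref{eq:main-Lp}
follows from \eqref{eq:volume}. If \(T^*<\infty\), the vorticity maximum
is unbounded by the Beale--Kato--Majda criterion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:axisymmetric}]
Suppose first that \(\Gamma_0>0\). Estimates \eqref{eq:main} and
\eqref{eq:main-Lp} are the case \(u_0=\bar u_0\) of
Theorem~\ref{thm:main}. To prove \eqref{eq:bulk}, fix \(\gamma<\Gamma_0\)
and \(\mu>0\). By \eqref{eq:sup-margin}, there are \(\tau\) and \(L_0\)
with \(\Delta(u(\tau),L_0)\geq\gamma\). For \(t>\tau\), apply
Proposition~\ref{prop:spreading} from time \(\tau\), with
\(\lambda=(\mu t)^{1/2}\). Using \eqref{eq:C-axisymmetric}, we obtain,
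for some \(L\geq(\mu t)^{1/2}\),
\[
 \gamma-\frac{2\mu t}{t-\tau}\leq\Ccal(t,L)
 \leq\iint_{\Pp\cap\{r>\sigma t^{1/2}\}}\eta_+\dd r\dd z
 +\frac{m_0\sigma^2}{\mu}.
\]
Let \(t\to\infty\) and then \(\gamma\to\Gamma_0\). With
\(\mu=\sigma(m_0/2)^{1/2}\), the total loss is
\(2\sqrt2\,\sigma m_0^{1/2}\). This proves \eqref{eq:bulk}.

Now suppose that \(\Gamma_0=0\) and \(u_0\neq0\), so that \(E>0\). If
\(\Delta(u(\tau),L)>0\) for some \(\tau\geq0\) and \(L>0\), then
Theorem~\ref{thm:criterion} and \eqref{eq:volume} give growth at the rate
\(t^{1/2}\), and we are done. Otherwise, Proposition~\ref{prop:entry}
implies
\begin{equation}\label{eq:B-small}
 B(t,L)\leq CL^{-1/5}\qquad(t\geq0,\ L\geq2).
\end{equation}

Fix \(t\geq1\), and put
\(M:=1+\sup_{0\leq s\leq t}\|\Om(s)\|_{L^\infty}\). The constants below
depend only on \(u_0\). The set \(\{\Om(s)\neq0\}\) has volume
\(\mathcal V_0\). Hence, for \(0\leq s\leq t\),
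\[
 \|\Om(s)\|_{L^{7/6}}\leq CM,\qquad
 \|u(s)\|_{L^\infty}
 \leq C\|\Om(s)\|_{L^1}^{1/3}\|\Om(s)\|_{L^\infty}^{2/3}\leq CM.
\]
The first bound, Lemma~\ref{lem:interpolation}, and \eqref{eq:Z} give
\[
 -Z(t)\geq2c_1tM^{-28}-|Z(0)|
\]
for some \(c_1>0\). The second bound allows us to take \(S(t)=c_2Mt\) in
\eqref{eq:B-expansion}.

If \(c_1tM^{-28}\leq|Z(0)|\), then \(M\geq ct^{1/28}\). In the opposite
case, \(-Z(t)\geq c_1tM^{-28}\). Choose
\[
 L=\Lambda tM^{30},\qquad
 \Lambda:=\max\left\{2,\frac{2m_0c_2^2}{c_1}\right\}.
\]
Since \(\Gamma_0=0\), estimate \eqref{eq:B-expansion} yields
\[
 B(t,L)\geq\frac{c_1}{\Lambda M^{58}}-\frac{m_0c_2^2}{\Lambda^2M^{58}}
 \geq\frac{c_1}{2\Lambda M^{58}}.
\]
Comparison with \eqref{eq:B-small} gives \(M^{52}\geq ct^{1/5}\). In both
cases \(M\geq ct^{1/260}\), which proves (ii).

Finally, \(u(x,t)\mapsto-u(x,-t)\) maps solutions to solutions and
reverses the sign of \(\Gamma_0\). Thus (i) or (ii) applies to every
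nonzero datum in \(\Acal\) in at least one direction of time.
\end{proof}

\begin{remark}\label{rem:examples}
Criterion \eqref{eq:criterion} holds for thin flows of arbitrary
horizontal shape. Let \(f\in C_c^\infty(\R^2)\) satisfy
\(\int G_1f\dd y<0\). Let \(\beta\in C_c^\infty(\R)\) be odd with
\(\beta'(0)=1\). For \(0<\delta\leq1\), the field
\[
 u_0(y,z)=\bigl(\beta'(z/\delta)\nabla f(y),\
 -\delta\beta(z/\delta)\,\nabla\cdot\nabla f(y)\bigr)
\]
belongs to \(\Xcal\) and has energy \(O(\delta)\). By \eqref{eq:linear}
and an integration by parts on \(\Sigma\),
\[
 \Ccal(u_0,1)=-\int_{\R^2}G_1f\dd y+O(\delta^{1/2}).
\]
Hence \eqref{eq:criterion} holds with \(L_0=1\) for all small
\(\delta\).
\end{remark}

\begin{remark}\label{rem:large}
Once the growth has started, even large perturbations cannot stop it. Let
\(u\) be a global solution satisfying \eqref{eq:criterion}. At time
\(t\), there is \(L\geq\frac12(\gamma t)^{1/2}\) with
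\(\Ccal(u(t),L)\geq\gamma/2\). If \(w\in\Xcal\) vanishes on \(\Sigma\),
then \eqref{eq:linear} and \eqref{eq:W-bounds} give
\[
 \Delta(u(t)+w,L)\geq\frac\gamma2
 -(a_0+K)\bigl(E^{1/2}+\|w\|_{L^2}\bigr)L^{-1/2}.
\]
So there is \(c>0\) such that, for all large \(t\), the datum \(u(t)+w\)
satisfies \eqref{eq:criterion} whenever \(\|w\|_{L^2}\leq ct^{1/4}\).
\end{remark}

\begin{remark}\label{rem:scope}
The scaling \(u\mapsto\lambda^{-1}u(x/\lambda,t/\lambda^2)\) leaves
\(\gamma\) unchanged and multiplies \(\|\Om\|_{L^1}\) by \(\lambda\).
Consequently, \eqref{eq:criterion-growth} is optimal up to a constant
among lower bounds that depend only on \(\gamma\) and \(t\) and hold for
all \(t<T^*\). Individual solutions can grow faster \cite{CFQ,DJMW}, and
we do not know whether any solution covered by Theorem~\ref{thm:main}
grows as slowly as \(t^{1/2}\). The reflection symmetry and the vanishing
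of the vorticity on \(\Sigma\) are both used in
Lemma~\ref{lem:identities}. Whether either can be removed from
Theorem~\ref{thm:main} is left open.
\end{remark}

\appendix
\section{Integrations by parts}\label{app:parts}

\begin{proof}[Proof of Lemma~\ref{lem:identities}]
We integrate over \(\Rp\cap\{|x|<R\}\) and let \(R\to\infty\). For
\eqref{eq:linear}, use
\[
 \nabla\cdot(v\times W)=(\nabla\times v)\cdot W-v\cdot V,\qquad
 (v\times W)\cdot n=(n\times v)\cdot W.
\]
By \eqref{eq:decay}, the flux through the hemisphere is \(O(R^{-1})\).

For \eqref{eq:quadratic}, recall that
\(v\times(\nabla\times v)=\frac12\nabla|v|^2-(v\cdot\nabla)v\). Both
\(v\) and \(V\) are divergence-free, so
\[
 [v\times(\nabla\times v)]\cdot V
 =\nabla\cdot\left(\tfrac12|v|^2V-(v\cdot V)v\right)
 +\nabla V:(v\otimes v).
\]
On \(\Sigma\) we have \(v\cdot n=0\), and the flux through the hemisphere
is \(O(R^{-4})\).

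For \eqref{eq:evolution}, multiply \eqref{eq:vorticity} by \(W\) and move
the curl onto \(W\). No boundary term appears, because \(u\times\Om\)
vanishes on \(\Sigma\) and is compactly supported, locally uniformly in
time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:multiplier}]
The function \(\eta\) solves
\(\partial_t\eta+\partial_r(u^r\eta)+\partial_z(u^z\eta)=0\), with
\(u^r=0\) on \(r=0\) and \(u^z=0\) on \(z=0\). Hence
\[
 \frac{\dd}{\dd t}\iint_{\Pp}\phi\eta\dd r\dd z
 =\iint_{\Pp}(\phi_r\,\eta u^r+\phi_z\,\eta u^z)\dd r\dd z.
\]
The constraint \(\partial_ru^r+\partial_zu^z=-u^r/r\) gives the pointwise
identities
\begin{align*}
 \eta u^r&=\partial_r(u^ru^z)
 +\tfrac12\partial_z\bigl[(u^z)^2-(u^r)^2\bigr]+\frac{u^ru^z}{r},\\
 \eta u^z&=\tfrac12\partial_r\bigl[(u^z)^2-(u^r)^2\bigr]
 -\partial_z(u^ru^z)-\frac{(u^r)^2}{r}.
\end{align*}
Insert them and integrate by parts once. The product \(u^ru^z\) vanishes
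on \(\partial\Pp\), and the remaining boundary terms are those in
\eqref{eq:multiplier}. Estimate \eqref{eq:decay} and the vanishing of
\(u^r\) on the axis give \(|u^r|\leq Cr(1+\varrho)^{-3}\) at each time.
So all integrals converge absolutely, and the contribution of the arc
\(\{\varrho=R\}\) is \(O(R^{-3})\). No sign of \(\eta\) has been used.

Identity \eqref{eq:stokes} follows by integrating
\(\phi(\partial_ru^z-\partial_zu^r)\) by parts. The arc
\(\{\varrho=R\}\) contributes \(O(R^{-1}\log R)\).
\end{proof}

\end{document}
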